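\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\mat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}
\title{Hecke neighbours and the number of Zaremba numerators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large fixed $M$, we prove the expected asymptotic formula for the number of reduced fractions $a/q$ with partial quotients at most $M$. It holds for the integers $q\le N$ that have a simple prime factor in a wide range, with at most $N^{1/3+\epsilon}$ exceptions when $M\geq M(\epsilon)$.
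\end{abstract}
\maketitle

\section{Introduction}

Write a reduced fraction in $(0,1)$ as a continued fraction $a/q=[a_1,\dots,a_s]$ with $a_s\ge2$, and put
$$R_M(q)=\#\{0<a<q/2:\ (a,q)=1,\ a_1,\dots,a_s\le M\}.$$
Passing from $a$ to $q-a$ changes the largest partial quotient by at most one. So Zaremba's conjecture \cite{Zar} says that, for some $M$, we have $R_M(q)>0$ for all $q\ge3$.

Let $\cC_M$ be the set of irrationals in $(0,1)$ with partial quotients at most $M$, and let $\delta=\delta_M$ be its Hausdorff dimension. The heuristics of Hensley \cite{Hen96} and Bourgain--Kontorovich \cite{BK} suggest a much sharper statement.

\begin{conj}\label{conj}
For $M\ge2$ there is $c_M>0$ such that $R_M(q)\sim c_M\varphi(q)q^{2\delta-2}$ as $q\to\infty$.
\end{conj}

Our result is the following. Here $r\Vert q$ means $r\mid q$ and $r^2\nmid q$.

\begin{theorem}\label{main}
There are absolute constants $C,M_0$ with the following property. Let $M\ge M_0$ and $\eta=C(\log M)/M$. Then there is $c_M>0$ such that for every $\gamma>0$, every $N\ge N_0(M,\gamma)$ and every prime $r\ge N^\eta$, the estimate
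\begin{equation}\label{asym}
|R_M(q)-c_M\varphi(q)q^{2\delta-2}|\le\gamma\,\varphi(q)q^{2\delta-2}
\end{equation}
holds for all $q\in[N,2N]$ with $r\Vert q$, with at most $(N/r)^{1/3}N^\eta$ exceptions.
\end{theorem}

\begin{corollary}\label{cor}
Let $M,\eta,\gamma$ be as above.
\begin{enumerate}
\item Let $\eta\le\theta\le1/4$. The integers $q$ having a prime $r\Vert q$ in $[q^\eta,q^\theta]$ have lower density $1-O(\eta/\theta)$. Among those up to $N$, at most $O_{M,\gamma}(N^{1/3+2\theta/3+\eta})$ violate \eqref{asym}.
\item The integers $n$ for which $q=n^2+1$ satisfies \eqref{asym} have lower density $1-O(\eta)$.
\end{enumerate}
\end{corollary}

Bourgain--Kontorovich \cite{BK} proved Zaremba's conjecture for almost all $q$ with $M=50$, and Huang \cite{Hu} reached $M=5$. Magee--Oh--Winter \cite{MOW} reduced the number of exceptions to $O(N^{1-c})$ for some $c>0$. Building on \cite{MMS}, Shkredov \cite{Sh} announced the conjecture for a class of denominators containing the primes, and Zhang \cite{Zh} announced it for all $q$. On his class, Shkredov states a lower bound $q^{2\delta_M-1-o(1)}$ for the number of numerators with partial quotients at most $100M$. This is a power of $q$ below the prediction, and he asks for the correct order. Theorem \ref{main} answers this question, with an asymptotic formula, for the denominators it covers. The exceptional set can be made smaller than $N^{1/2}$, which is what allows us to treat a sequence as sparse as $n^2+1$.

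The fractions with denominator $rm$ are Hecke neighbours of those with denominator $m$. After some preparation in \S\ref{geo}, we show in \S\ref{exp} that most fractions have the expected number of neighbours with bounded partial quotients. In \S\ref{count} we show that the graph defined by the equation $v\cdot w\in\cQ$ has few large singular values, even for a sparse set $\cQ$. In \S\ref{end} we combine the two facts. The splitting of a denominator as $v\cdot w$ is used as in \cite{BK}. Playing a bound for the number of large eigenvalues against a multiplicity is an idea of Sarnak--Xue \cite{SX}.

\begin{remark}
We fall short of Conjecture \ref{conj}. The bound $M$ must be large, exceptions remain, and prime $q$ are not covered. Thus Theorem \ref{main} sharpens the conclusion of \cite{Zh} from existence to an asymptotic count, but it does not imply the existence statement for every $q$.
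\end{remark}

\begin{remark}
No result of \cite{Sh} or \cite{Zh} is used below. We have not been able to verify the last step outlined in \cite[\S4]{Zh}. It draws a contradiction from a few well-spaced elements of $A\cap A^{-1}$ with a large central partial quotient, and we would expect most elements of that set to have one.
\end{remark}

From now on $M$ is large and $\varepsilon=1-\delta$. By Hensley \cite{Hen92}, $\varepsilon\sim6/(\pi^2M)$, so $\varepsilon\le1/M$. Implied constants may depend on $M$, except for those inside exponents, which are absolute.

\section{Geodesics with bounded partial quotients}\label{geo}

Let $\xi\ne\zeta$ be points of $\mathbb P^1(\R)$, and let $c\in\mathbb P^1(\mathbb Q)\setminus\{\xi,\zeta\}$. Choose $g\in\GL(\Z)$ with $gc=\infty$, and let $n_c(\xi,\zeta)$ be the number of integers in the closed interval between $g\xi$ and $g\zeta$. Put $F(\xi,\zeta)=1$ if $n_c(\xi,\zeta)\le M+1$ for all such $c$, and $F(\xi,\zeta)=0$ otherwise. Then $F$ is symmetric and $\GL(\Z)$-invariant. For disjoint sets $U,V$, put $F(U,V)=1$ if $F$ takes the value $1$ on $U\times V$, and $F(U,V)=0$ otherwise.

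Let $0<x<1/2$. If $c\neq x$ is the $i$-th convergent of $x$, then $n_c(\infty,x)=a_{i+1}+1$. For other $c$, Legendre's theorem gives $n_c(\infty,x)\le3$. Hence, for $q\geq3$,
\begin{equation}\label{RF}
2R_M(q)=\sum_{a\bmod q,\ (a,q)=1}F(\infty,a/q).
\end{equation}
We also use the classical coding of geodesics \cite{Se}. Every pair of distinct irrationals is $\GL(\Z)$-equivalent to a pair $(\xi,\zeta)\in(-\infty,-1)\times(0,1)$. For such a pair, $F=1$ exactly when $-1/\xi$ and $\zeta$ lie in $\cC_M$. The geodesics of these pairs with $F=1$ form a compact subset $\Omega$ of the unit tangent bundle $\mathcal X$ of the modular surface.

Put $\tau=(M+4)^{-4}$. Call two disjoint sets $U,V\subset\mathbb P^1(\R)$ \emph{separated} if
$$\frac{|\xi-\xi'|\,|\zeta-\zeta'|}{|\xi-\zeta|\,|\xi'-\zeta'|}\le\tau\qquad(\xi,\xi'\in U,\ \zeta,\zeta'\in V).$$
This notion is $\GL(\R)$-invariant. For $0<x<x'\le(1+\tau)x$, the arcs $[-\infty,0]$ and $[x,x']$ are separated.

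\begin{lemma}[product structure]\label{prod}
If $U_0,V_0$ are separated, $U\subset U_0$ and $V\subset V_0$, then $F(U,V)=F(U,V_0)F(U_0,V)$.
\end{lemma}

\begin{proof}
Let $F(\xi,\zeta)=F(\xi',\zeta')=1$ with $\xi,\xi'\in U_0$ and $\zeta,\zeta'\in V_0$. It suffices to show that $F(\xi,\zeta')=1$. If not, we may assume that $n_\infty(\xi,\zeta')\ge M+2$.

Each of $|\xi-\zeta|$ and $|\xi'-\zeta'|$ is less than $M+2$ when it is finite. By separation, one of $|\xi-\xi'|$ and $|\zeta-\zeta'|$ is less than $1/(M+4)$. This remains true if $\zeta$ or $\xi'$ is $\infty$. By symmetry suppose $|\zeta-\zeta'|<1/(M+4)$. Some integer $j$ lies between $\xi$ and $\zeta'$ but not between $\xi$ and $\zeta$. Then $0<|\zeta-j|<1/(M+4)$ and $|\xi-j|\ge1$. Applying $z\mapsto1/(z-j)$ gives $n_j(\xi,\zeta)\ge M+3$, a contradiction.
\end{proof}

The perpendiculars at the two ends of a geodesic segment cut off two disjoint closed boundary arcs. We call the sets of irrational points in these arcs the \emph{shadows} of the segment. The segment is \emph{admissible} if $F=1$ on its pair of shadows. Let $B(t)$ be the Haar probability of the set of vectors in $\mathcal X$ that begin an admissible segment of length $t$. Also put
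$$\cC=\{x\notin\mathbb Q:F(\infty,x)=1\}=\Z\pm(\cC_M\cap(0,\tfrac12)),$$
$$A(t)=\operatorname{meas}\{x\in\R/\Z:\operatorname{dist}(x,\cC)\le e^{-t}\}.$$
Both functions are non-increasing. Since $A(t)$ is the sum of $\min(2e^{-t},|I|)$ over the gaps $I$ of $\cC$, it is Lipschitz and $|A'|\le A$.

\begin{lemma}\label{mink}
There are $c_1,c_2>0$ such that $A(t)\sim c_1e^{-\varepsilon t}$ and $B(t)\sim c_2e^{-\varepsilon t}$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The self-conformal set $\cC_M$ is non-lattice, because $\log\frac{1+\sqrt5}2$ and $\log(1+\sqrt2)$ are incommensurable. By Kesseb\"ohmer--Kombrink \cite{KK}, whose proof rests on Lalley's renewal theorem \cite{La}, the measures $\rho^{-\varepsilon}\mathbf 1\{\operatorname{dist}(x,\cC_M)\le\rho\}\,dx$ therefore converge weakly as $\rho\to0$. The limit is a positive multiple of the $\delta$-conformal measure. This gives the claim for $A$. The convergence persists under a smooth change of variable.

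The midpoint of an admissible segment of length $t$ lies within $o(1)$ of $\Omega$. Cover $\Omega$ by finitely many charts $(\xi,\zeta,u)$, where $(\xi,\zeta)\in(-\infty,-1)\times(0,1)$ and $u$ is the signed distance from the top of the geodesic. Haar measure is a multiple of $|\xi-\zeta|^{-2}d\xi\,d\zeta\,du$. The segment with midpoint $(\xi,\zeta,u)$ has shadows around $\xi$ and $\zeta$ of radii $(1+o(1))|\xi-\zeta|e^{-t/2\pm u}$. It is admissible exactly when they meet $-1/\cC_M$ and $\cC_M$ respectively. Take a fine partition of unity, so that the radii are almost constant on each piece, and apply the weak convergence in $\xi$ and in $\zeta$. This gives the claim for $B$.
\end{proof}

\section{Expansion along Hecke neighbours}\label{exp}

Let $\cH_D$ be the set of integer $2\times2$ matrices with coprime entries and determinant $\pm D$, modulo $\GL(\Z)$ on the left. As a right $\GL(\Z)$-space it is $\mathbb P^1(\Z/D\Z)$, so $D\le|\cH_D|\ll D\log 2D$. If $(d,r)=1$, then $\cH_{dr}=\cH_d\times\cH_r$, and the fibre over $k\in\cH_d$ is $\{hk:h\in\cH_r\}$.

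Throughout this section $N$ is large, $r\in[N^\eta,2N]$ is prime, and $d\le N$ is coprime to $r$. We put
$$\ell=\tfrac1{100}\eta\log N,\qquad L=\lceil10\log M\rceil,\qquad s=e^{-\ell/10},$$
so that $r\ge e^{100\ell}$. A quantity is \emph{negligible} if it is $O(e^{-c\ell/L})$ with an absolute $c>0$. We will decrease $c$ only an absolutely bounded number of times. Since $\ell/L\geq C(\log N)/(2000M)$, we may fix $C$ so large that each negligible quantity below stays negligible when multiplied by $N^{3/M}$. We then take $M_0$ large, in particular so that $\eta<1/100$.

For real $y$, let $S_y^-(t)$ and $S_y^+(t)$ be the sets of irrationals $z$ with $|z-y|\ge e^{-t}$ and $|z-y|\le e^{-t}$ respectively. Put $S_y^-(-\infty)=\{\infty\}$ and $S_y^+(\infty)=\{y\}$. For $t<t'$ define
$$Z_y(t,t')=\E_{h\in\cH_r}F\big(hS_y^-(t),hS_y^+(t')\big).$$
This lies in $[0,1]$, increases with $t$ and decreases with $t'$.

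Let $\cF(d,Y)$ be the set of reduced fractions in $(0,1)$ with denominator $dm$, where $Y/4\le m\le8Y$. Its points are at least $(64dY^2)^{-1}$ apart. We write $\E_y$ for $(dY^2)^{-1}\sum_{y\in\cF(d,Y)}$.

\begin{theorem}[concentration]\label{conc}
Let $Y=N/(rd)\ge N^\eta$. There is a Lipschitz function $\Theta$ on $[Y/4,8Y]$ such that
$$\Theta(m)=(c_1^2/c_2+o(1))(rdm)^{-2\varepsilon},\qquad \Theta'\ll1/Y,$$
and $\E_y|Z_y(-\infty,\infty)-\Theta(m)|$ is negligible. The $o(1)$ is uniform in $r,d,m$.
\end{theorem}

We first show that values of $Z_y$ on overlapping intervals can be glued. We then treat short segments, rays, and whole geodesics.

\subsection{A Rank One Estimate}
Let $g_a=\mat{0&1\\1&a}$ and $\Sigma=\{g_ag_b:a,b\in\{1,2\}\}$. The set $\Sigma^{-1}\Sigma$ contains $\mat{1&1\\0&1}$ and $\mat{0&-1\\1&2}$, so it generates $\SL(\Z)$. We use Selberg's theorem \cite{Sel} in the form of property $(\tau)$ \cite[Ch.~4]{Lu}. In every unitary representation of $\SL(\Z)$ that factors through a congruence quotient,
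\begin{equation}\label{tau}
\max_{g\in\Sigma^{-1}\Sigma}\|g\Phi-\Phi\|\ge c\|\Phi-\Pi\Phi\|,
\end{equation}
where $\Pi$ is the projection to invariant vectors and $c>0$ is absolute.

Let $\sigma_1,\dots,\sigma_n$ be independent random elements of $\Sigma$, taking each value with probability at least $1/64$. Fix $P_0,\dots,P_{n-1}\in\GL(\Z)$ and functions $W_i:\cH_{dr}\times\Sigma\to[0,1]$. For $\omega_0\in\cH_{dr}$ put $\omega_i=\omega_{i-1}P_{i-1}\sigma_i$. For $f,\psi:\cH_{dr}\to[0,1]$ and $k\in\cH_d$, let
$$[f,\psi]=\E_{\omega_0\in\{k\}\times\cH_r}\ f(\omega_0)\prod_{i=1}^nW_i(\omega_{i-1},\sigma_i)\ \psi(\omega_n).$$

\begin{proposition}\label{rank}
With absolute constants,
$$\E_\sigma\E_k\big([f,\psi][f',\psi']-[f,\psi'][f',\psi]\big)^2\ll e^{-cn}+r^{-1/2}.$$
\end{proposition}

\begin{proof}
We work in $L^2$ of the probability space $\cH_d\times\cH_r^4$, with points $x=(k,h_1,\dots,h_4)$. Write
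$$(\psi\wedge\psi')(h_1,h_2)=\psi(k,h_1)\psi'(k,h_2)-\psi'(k,h_1)\psi(k,h_2).$$
Put $\Phi_n=(\psi\wedge\psi')(h_1,h_2)\cdot(\psi\wedge\psi')(h_3,h_4)$ and
$$\Phi_{i-1}(x)=\E_{\sigma_i}\prod_{j=1}^4W_i((k,h_j),\sigma_i)\ \Phi_i(xP_{i-1}\sigma_i).$$
The quantity to be bounded is $\langle f\otimes f'\otimes f\otimes f',\Phi_0\rangle\le\|\Phi_0\|$.

We claim that $\|\Pi\Phi_i\|^2\ll1/r$. Each $\Phi_i$ is an average of functions of the same form as $\Phi_n$, so we may take $i=n$. Since $(d,r)=1$, it suffices to fix $k$ and project to the $\SL(\mathbb F_r)$-invariants. The squared norm of this projection is
$$4\,\E_{g\in\SL(\mathbb F_r)}\big(\langle\psi,g\psi\rangle\langle\psi',g\psi'\rangle-\langle\psi,g\psi'\rangle\langle\psi',g\psi\rangle\big)^2.$$
The functions of mean zero on $\mathbb P^1(\mathbb F_r)$ form an irreducible representation of dimension $r$. By Schur orthogonality, each inner product above equals the product of the two means, up to an error of mean square at most $1/r$. The products of means cancel, and the claim follows.

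Next write $\Phi^\sigma(x)=\Phi_i(xP_{i-1}\sigma)$ and $\Phi_{i-1}=\E_\sigma W^\sigma\Phi^\sigma$, where $0\le W^\sigma\le1$. Since $1-W^2\ge(1-W)^2$ on $[0,1]$,
\begin{align*}
\|\Phi_i\|^2-\|\Phi_{i-1}\|^2
&=\E_\sigma\big(\|\Phi^\sigma\|^2-\|W^\sigma\Phi^\sigma\|^2\big)+\E_\sigma\|W^\sigma\Phi^\sigma-\Phi_{i-1}\|^2\\
&\ge\tfrac12\E_\sigma\|\Phi^\sigma-\Phi_{i-1}\|^2\ \ge\ \tfrac1{256}\max_{\sigma,\sigma'}\|\Phi^\sigma-\Phi^{\sigma'}\|^2.
\end{align*}
By \eqref{tau} and the claim, $\|\Phi_{i-1}\|^2\le(1-c)\|\Phi_i\|^2+O(1/r)$. Iterating gives the result.
\end{proof}

\subsection{Gluing}
In the next two lemmas we assume $N^\eta\le Y\le N^{10}$ and $\log d\le T\le\log(dY)$. We write $\E_t$ for the average over $t_1,t_2,t_3$ in the unit intervals starting at $T$, $T+\ell$ and $T+2\ell$ respectively.

\begin{lemma}\label{glue}
The quantity
$$\E_y\E_t\big|Z_y(-\infty,t_3)Z_y(t_1,t_2)-Z_y(-\infty,t_2)Z_y(t_1,t_3)\big|$$
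is negligible. The same holds with $t_3=\infty$.
\end{lemma}

\begin{proof}
Each element of $\cF(d,Y)$ is uniquely $ky$ with $y=a/m\in\cF(1,Y)$ and $k=\mat{1&b\\0&d}$, $0\le b<d$. Moreover $kS_y^\pm(t)=S_{ky}^\pm(t+\log d)$. We subtract $\log d$ from all the times, so that $0\le T\le\log Y$, and put $Z^k(U,V)=\E_{h\in\cH_r}F(hkU,hkV)$. At the cost of a factor $\log N$, it suffices to bound the average over $y\in\cF(1,Y)$, all $k\in\cH_d$ and $t$ of
\begin{equation}\label{det}
\big|Z^k(\{\infty\},V')Z^k(U,V)-Z^k(\{\infty\},V)Z^k(U,V')\big|,
\end{equation}
where $U=S_y^-(t_1)$, $V=S_y^+(t_2)$ and $V'=S_y^+(t_3)$. We will freeze all but a few well-spaced partial quotients, as in the appendix to \cite{MOW}.

\emph{Step 1: regular fractions.} Let $p_i/q_i$ be the convergents of $y$, and let $j$ be least with $q_{j-1}\ge e^{T/2+\ell/10}$. For a small absolute $c_0>0$, put $n_0=\lfloor c_0\ell/L\rfloor$ and $j'=j+n_0(L+2)+L$. Among the positions $j+1,\dots,j'$, mark $n_0$ adjacent pairs, with $L$ unmarked positions before, between and after them. Call a marked pair \emph{active} if both its partial quotients lie in $\{1,2\}$. Call $y$ \emph{regular} if
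$$q_{j'+1}\le Q:=e^{T/2+\ell/3}$$
and at least $c_0n_0$ pairs are active.

Irregular real numbers have negligible Lebesgue measure. Indeed, $q_{j-1}>e^{T/2+\ell/5}$ forces $\|uy\|<e^{-T/2-\ell/5}$ for some positive integer $u<e^{T/2+\ell/10}$, and this has measure $O(s)$. Conditionally on any preceding partial quotients, $a_i=a$ has probability comparable to $a^{-2}$, with absolute constants. Hence $\prod_{i=j}^{j'+1}(a_i+1)^{1/2}$ has mean $\ll e^{O(c_0\ell)}$. By Markov's inequality, $q_{j'+1}/q_{j-1}\le e^{\ell/10}$ off a negligible set. Chernoff's bound deals with the number of active pairs.

Regularity depends only on the longest initial word whose continuant is at most $Q$. Each such word determines an interval of length at least $1/(2Q^2)$, and $Q\le Y^{5/6}$. So only a negligible proportion of $\cF(1,Y)$ is irregular. We discard it.

\emph{Step 2: classes.} The \emph{class} of a regular $y$ with $n$ active pairs consists of the $4^n$ fractions obtained by varying these pairs in $\{1,2\}^2$. Distinct classes are disjoint. Identify a word with the product of its matrices $g_a$. Then the word $a_1\cdots a_{j'}$ of a member of the class is
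$$G=G_0P_0\sigma_1P_1\cdots\sigma_nP_n,\qquad\sigma_i\in\Sigma.$$
Here $G_0$ has length $j$, each $P_i$ has length at least $L$, and only the $\sigma_i$ vary.

As a function of one active pair $(a,b)$, the denominator $m$ is proportional to $(a+x)(b+x')+1$. The numbers $x,x'\in[0,1]$ are determined up to $2^{-L+O(1)}$ by the two adjacent words $P_i$. Change the pairs one at a time. It follows that the probability measure on the class proportional to $m^{-2}$ is at most $e^{O(n2^{-L})}$ times a product measure of the kind allowed in Proposition \ref{rank}.

\emph{Step 3: factorization.} Put $G_i=G_{i-1}P_{i-1}\sigma_i$, $U_i=G_i[-\infty,0]$ and $V_i=G_iP_i[0,\infty]$. The $U_i$ increase and the $V_i$ decrease. By the choice of $L$, the endpoints of $P_i[0,\infty]$ have ratio at most $1+\tau$, so $U_i$ and $V_i$ are separated. For $U\subset U_0$, $V\subset V_n$ and $h\in\cH_{dr}$, Lemma \ref{prod} gives
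$$F(hU,hV)=F(hU,hV_0)\prod_{i=1}^nF(hU_{i-1},hV_i)\ F(hU_n,hV).$$
With $\omega_i=hG_i$, the $i$-th factor in the product is a function of $(\omega_{i-1},\sigma_i)$. If $U$ and $G^{-1}V$ are constant on the class, then the two outer factors are functions of $\omega_0$ and of $\omega_n$.

Now apply Proposition \ref{rank}, Cauchy--Schwarz and Step 2. We conclude that \eqref{det} has negligible average over $k$ and over the class weighted by $m^{-2}$, provided that $U\subset U_0$, that $V,V'\subset V_n$, and that $U$, $G^{-1}V$, $G^{-1}V'$ are constant on the class.

\emph{Step 4: the shadows.} The set $V'=\{y\}$ satisfies these conditions. The other sets must be adjusted slightly. For each class fix $\iota\in\SL(\Z)$ sending $G^{-1}y$ to $\infty$, and put
\begin{align*}
U(t)&=\{z\in U_0\text{ irrational}:|z-p_j/q_j|\ge e^{-t}\},\\
V(u)&=\{z\in V_n\text{ irrational}:|\iota G^{-1}z-\iota\infty|\ge e^u\}.
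\end{align*}
For fixed $t$ and $u$, these sets satisfy the conditions of Step 3.

Let $y$ be regular. The complement of $U_0$ is an interval containing $y$, with endpoint $p_j/q_j$ and length at most $e^{-T-\ell/5}$. Both endpoints of $V_n$, one of which is $G\infty$, are at distance at least $1/(2Q^2)$ from $y$. Finally, $g=\iota G^{-1}$ sends $y$ to $\infty$, so $|gz-g\infty|=1/(m^2|z-y|)$. These facts give
\begin{gather*}
S_y^-(t_1-s)\subset U(t_1)\subset S_y^-(t_1+s),\\
S_y^+(t_i+s)\subset V(t_i-2\log m)\subset S_y^+(t_i-s)\qquad(i=2,3).
\end{gather*}
By monotonicity, replacing the shadows by these sets changes the $t$-average of \eqref{det} by $O(s)$.

Extend the integration over each $u_i=t_i-2\log m$ to a fixed interval of length $O(\log N)$. Bound $Y^{-2}$ by $64m^{-2}$, and extend the sum over $y$ to whole classes. All the denominators that occur are $N^{O(1)}$, so the total weight is $O(\log N)$. Step 3 now completes the proof.
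\end{proof}

\subsection{Short Segment Case}

\begin{lemma}\label{short}
For $i=2,3$, the quantity $\E_y\E_t|Z_y(t_1,t_i)-B(t_i-t_1)|$ is negligible.
\end{lemma}

\begin{proof}
Put $\rho=e^{-t_1}$. If $y+\sqrt{-1}\rho$ has height greater than $H\geq 2$ on the modular surface, then $\|uy\|<(\rho/H)^{1/2}$ for some positive integer $u<(\rho H)^{-1/2}$. Such $y$ have measure at most $2/H$. Moving $y$ by $(dY^2)^{-1}$ changes the height by a bounded factor. By the spacing of $\cF(d,Y)$, we may therefore assume that the height is at most $e^\ell$.

Let $\lambda=t_i-t_1\le3\ell$, and let $\chi_\lambda$ be the indicator function of the set defining $B(\lambda)$. Then $Z_y(t_1,t_i)=\mathcal T_r\chi_\lambda(x)$. Here $x$ is the downward vector at $y+\sqrt{-1}\rho$, and $\mathcal T_r$ is the Hecke operator normalized as an average. On functions of mean zero in $L^2(\mathcal X)$, it has norm $O(r^{-1/4})$; see \cite{COU}.

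Shorten the segment by $s$ at both ends, and then move its initial vector by at most $e^{-5\ell}$, to a vector $x'$. The new shadows contain the old ones, so $\mathcal T_r\chi_\lambda(x)\le\mathcal T_r\chi_{\lambda-2s}(x')$. These $x'$ fill a set of measure $\gg e^{-15\ell}$ in $\mathcal X$. Hence
$$Z_y(t_1,t_i)\le B(\lambda-2s)+O(r^{-1/4}e^{8\ell}).$$
Lengthening the segment gives the corresponding lower bound with $B(\lambda+2s)$. Since $B$ is monotone, $B(\lambda-2s)-B(\lambda+2s)$ has $t$-average $O(s)$.
\end{proof}

\subsection{Ray Case}
Put $\Delta(t)=\int_0^1|Z_y(-\infty,t)-A(t+\log r)|\,dy$.

\begin{lemma}\label{ray}
For $0\le T\le2\log N$, the integral $\int_T^{T+1}\Delta(t)\,dt$ is negligible.
\end{lemma}

\begin{proof}
Let $\alpha$ be the indicator function of the $\rho$-neighbourhood of $\cC$ in $\R/\Z$, where $\rho=e^{-t}/r$. It has $O(1/\rho)$ jumps and mean $A(t+\log r)$, and
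\begin{equation}\label{step}
Z_y(-\infty,t)=\frac1r\sum_{b\bmod r}\alpha\Big(\frac{y+b}r\Big)+O(1/r).
\end{equation}

Suppose first that $t\le3\ell$. By Parseval, $\Delta(t)^2\ll\sum_{k\ne0}|\widehat\alpha(kr)|^2+r^{-2}$. Since $\widehat\alpha(kr)\ll e^t/|k|$, the terms with $|k|>e^{8\ell}$ contribute $O(e^{-2\ell})$. So it is enough to prove
\begin{equation}\label{kauf}
\widehat\alpha(\nu)\ll e^{-5\ell}\qquad(|\nu|\ge r).
\end{equation}
We use Kaufman's method \cite{Ka}. Put $J=e^{5\ell}$ and $H=e^{10\ell}$. By symmetry we need only treat $\cC_M\cap(0,\frac12)$. Partition this set into $O(H^2)$ cylinders $g\cC_M$, where both entries of the bottom row $(c,c')$ of $g$ are $\asymp H$. Their $\rho$-neighbourhoods are disjoint. The contribution of $g$ to $\widehat\alpha(\nu)$ is
$$\int_0^1w_g(u)e^{-2\pi i\nu g(u)}du,\qquad w_g(u)=|g'(u)|\,\mathbf 1\{\operatorname{dist}(g(u),g\cC_M)\le\rho\}.$$
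Sort the $g$ into $O(J^2)$ boxes, on which $\det g$ is constant and $c,c'$ vary by factors $1+O(1/J)$. We have
$$|g(u)-g(u')|=\frac{|u-u'|}{(cu+c')(cu'+c')}.$$
Also, scaling the radius of a neighbourhood by $1+O(1/J)$ scales its measure by $1+O(1/J)$. So on each box we may replace all $w_g$ by one of them, with an $L^1$ error $O(H^{-2}/J)$ for each $g$.

Distinct $g,\tilde g$ in a box have distinct bottom rows, and
$$|g'(u)-\tilde g'(u)|\gg H^{-3}|(c-\tilde c)u+c'-\tilde c'|.$$
The first derivative test gives $\int_0^1e^{2\pi i\nu(g-\tilde g)}du\ll(H^3/r)^{1/2}$. Cauchy--Schwarz in $u$ on each box now yields
$$\widehat\alpha(\nu)\ll1/J+J/H+(H^3/r)^{1/4},$$
which proves \eqref{kauf}.

For larger $t$ we use induction in steps of length $\ell$. Apply Lemmas \ref{glue} and \ref{short} with $d=1$ and $Y=N^{10}$, and divide by $B(t_2-t_1)\gg N^{-\varepsilon}$. We find that
$$\E_t\E_y\Big|Z_y(-\infty,t_3)-\frac{B(t_3-t_1)}{B(t_2-t_1)}Z_y(-\infty,t_2)\Big|$$
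is negligible. The sum in \eqref{step} has $O(N^4)$ jumps, and $\cF(1,Y)$ has discrepancy $O(Y^{-1}\log Y)$. So we may replace $\E_y$ by $\int_0^1dy$.

The ratio above is at most $1$ and does not depend on $y$. A function within $\beta$ of a constant in $L^1$ is within $2\beta$ of its mean. Hence $\E_t\Delta(t_3)\le2\E_t\Delta(t_2)$, up to a negligible error. There are $O(1/\eta)$ steps, which affects only the implied constant.
\end{proof}

\subsection{General Case}
We now prove Theorem \ref{conc}. Take $T=\log(dY)$. If $t\le T+2\ell$ and $|y-y'|\le(dY^2)^{-1}$, then
$$Z_{y'}(-\infty,t+s)\le Z_y(-\infty,t)\le Z_{y'}(-\infty,t-s).$$
Average this over $y'$ in disjoint intervals around the points of $\cF(d,Y)$. Lemma \ref{ray} then shows that $\E_y|Z_y(-\infty,t)-A(t+\log r)|$ has negligible integral over $1\le t\le T+2\ell$.

For $y\in\cF(d,Y)$, some element of $\SL(\Z)$ sends $(y,\infty)$ to $(\infty,y^*)$ with $0<y^*<1$. The map $y\mapsto y^*$ permutes $\cF(d,Y)$ and preserves denominators. Since $F$ is symmetric,
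$$Z_y(t_1,\infty)=Z_{y^*}(-\infty,2\log(dm)-t_1),$$
and $2\log(dm)-t_1=T+O(1)$.

Insert these estimates and Lemma \ref{short} into Lemma \ref{glue}, with $t_3=\infty$, and divide by $B(t_2-t_1)$. For some choice of $t_1$ and $t_2$, we find that $\E_y|Z_y(-\infty,\infty)-\Theta(m)|$ is negligible, where
$$\Theta(m)=\frac{A(t_2+\log r)\,A(2\log(dm)-t_1+\log r)}{B(t_2-t_1)}.$$
The stated properties of $\Theta$ follow from Lemma \ref{mink} and $|A'|\le A$. \qed

\section{Counting solutions to a bilinear equation}\label{count}

For a real matrix $E$, let $\|E\|_1$ be the sum of its singular values and $\|E\|_2$ its Hilbert--Schmidt norm.

\begin{theorem}\label{bil}
Let $\cQ\subset[Y,2Y]$ be a set of $K$ integers. Suppose that for every $e\ge1$, the number $K_e$ of multiples of $e$ in $\cQ$ is at most $e^{-1/3}K$. Let $Y^{1/3}\le X\le2K$. Let $\mathcal V,\mathcal W$ be sets of primitive vectors $v,w\in\Z^2$ with
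$$0\le v_2<v_1\le2Y/X,\qquad0<w_2<w_1,\quad X\le w_1<2X.$$
Then every real matrix $E$ on $\mathcal V\times\mathcal W$ satisfies
$$\Big|\sum_{v\cdot w\in\cQ}E(v,w)\Big|^2\ll KY^{1/3}\|E\|_1^2+K^2Y^{o(1)}\|E\|_1\|E\|_2.$$
\end{theorem}

\begin{proof}
Let $\mathcal A(v,w)=\mathbf 1\{v\cdot w\in\cQ\}$. Given $w$ and $v\cdot w$, the residue of $v_2$ modulo $w_1$ is determined. So the diagonal entries of $\mathcal A^t\mathcal A$ are $\ll K(1+Y/X^2)\ll KY^{1/3}$. Let $\mathcal B$ be the off-diagonal part of $\mathcal A^t\mathcal A$. If $E=\sum s_i\alpha_i\beta_i^t$ is a singular value decomposition, then by Cauchy--Schwarz the left side is at most
$$\|E\|_1\sum_is_i\|\mathcal A\beta_i\|^2\ll KY^{1/3}\|E\|_1^2+\|E\|_1\|\mathcal B\|_2\|E\|_2.$$
It remains to show that $\|\mathcal B\|_2^2\ll K^4Y^{o(1)}$.

The number $\|\mathcal B\|_2^2$ counts the quadruples $(v,v',w,w')$ with $w\ne w'$ for which
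$$m_1=v\cdot w,\quad m_2=v\cdot w',\quad m_3=v'\cdot w,\quad m_4=v'\cdot w'$$
all lie in $\cQ$. Put $n=\det(w,w')$. Then $0<|n|\le4X^2$ and $n\mid m_1m_4-m_2m_3$. Since $w$ is primitive, $w'\equiv\lambda w\pmod n$ for some $\lambda$. This $\lambda$ satisfies $m_2\equiv\lambda m_1$ and $m_4\equiv\lambda m_3$. If these congruences are soluble, they have $(m_1,m_3,n)=(m_1,m_2,m_3,m_4,n)$ solutions modulo $n$.

Fix the $m_i$, $n$ and $\lambda$. The vectors $(w_1,w_1')$ and $(w_2,w_2')$ form a basis of the lattice $\{(x,x'):x'\equiv\lambda x\bmod n\}$, which has covolume $|n|$. The first vector satisfies
$$|w_1|\le2X,\qquad|m_1w_1'-m_2w_1|=|n|v_2\le2|n|Y/X.$$
These inequalities define a centred parallelogram of area at most $16|n|$, which contains $O(1)$ primitive vectors of the lattice. The second vector is then determined by $n$ and by $0<w_2<w_1$. Finally $v$ and $v'$ are determined. Therefore
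$$\|\mathcal B\|_2^2\ll\sum_{m_1,\dots,m_4\in\cQ}\ \sum_{\substack{0<n\le4X^2\\ n\mid m_1m_4-m_2m_3}}(m_1,m_2,m_3,m_4,n).$$
By the divisor bound, the terms with $m_1m_4=m_2m_3$ contribute $\ll K^2X^2Y^{o(1)}\ll K^4Y^{o(1)}$. The other terms contribute at most
$$Y^{o(1)}\sum_eeK_e^4\le Y^{o(1)}K^3\sum_eK_e\ll K^4Y^{o(1)}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}\label{end}

Put $c_M=c_1^2/(2c_2)$, and suppose there are more than $(N/r)^{1/3}N^\eta$ exceptions. Let $\mathcal E$ consist of at least half of them, chosen so that the difference in \eqref{asym} has constant sign on $\mathcal E$. Choose $d$ to maximize $d^{1/3}\#\{q\in\mathcal E:rd\mid q\}$. Then $r\nmid d$, because $r\Vert q$ for all $q\in\mathcal E$. Put
$$D=rd,\qquad Y=N/D,\qquad\cQ=\{m\in\Z:Dm\in\mathcal E\},\qquad K=|\cQ|.$$
Maximality gives $K\ge\frac12Y^{1/3}N^\eta$ and $K_e\le e^{-1/3}K$ for all $e$. Since $K\le2Y$, we have $Y\ge N^\eta$. Let $\Theta$ be the function from Theorem \ref{conc}. By the choice of $\mathcal E$,
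\begin{equation}\label{large}
\Big|\sum_{m\in\cQ}\Big(R_M(Dm)-\tfrac12\Theta(m)\varphi(Dm)\Big)\Big|\ge KN^{1-2\varepsilon-o(1)}.
\end{equation}
We will contradict this by means of Theorem \ref{bil}.

For a reduced fraction $a/m$, call $h\in\cH_D$ \emph{transversal} if $h\binom10$ and $h\binom am$ are both primitive. These are the classes of $\mat{1&b\\0&D}$ with $(a+bm,Dm)=1$. Let $\cN_0(a/m)$ be their number, and let $\cN(a/m)$ be the number of them with $F(h\infty,h(a/m))=1$. Put
$$E(a/m)=|\cH_D|^{-1}\big(\cN(a/m)-\Theta(m)\cN_0(a/m)\big)\ll1.$$
By \eqref{RF} and the symmetry $a\mapsto m-a$, the summand in \eqref{large} equals $|\cH_D|\sum_{0<a<m/2}E(a/m)$.

The transversality conditions at $d$ and at $r$ are separate, and the condition at $r$ excludes at most two points of each fibre over $\cH_d$. So Theorem \ref{conc} shows that
\begin{equation}\label{HS}
Y^{-2}\sum_{y\in\cF(1,Y)}E(y)^2\quad\text{is negligible.}
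\end{equation}

We now cut the continued fraction. For $a<m/2$, let $r_0=m,\ r_1=a,\ r_2,\dots$ be the remainders in Euclid's algorithm. Choose $j$ with $r_{j+1}<Y^{1/3}\le r_j$, and put $v=(q_j,q_{j-1})$ and $w=(r_j,r_{j+1})$. This is a bijection from the reduced fractions $a/m<1/2$ to the pairs of primitive vectors with
$$v\cdot w=m,\qquad0\le v_2<v_1,\qquad0<w_2<Y^{1/3}\le w_1.$$
We write $E(v,w)$ for $E(a/m)$.

Given $m$, $v_1$ and $w_2$, there are at most $(v_1,w_2)$ such pairs. If $w_1>Y^{1/3}N^\eta$, then $v_1\ll Y^{2/3}N^{-\eta}$. So each $m\in\cQ$ has at most $YN^{-\eta+o(1)}$ pairs of this kind. We divide the other pairs into dyadic ranges $X\le w_1<2X$, where $Y^{1/3}\le X\le Y^{1/3}N^\eta\le2K$.

Fix such an $X$. Let $\mathcal W$ be the set of all $w$ as above in this range. Let $\mathcal V$ be the set of all $v$ as above with $Y/(4X)\le v_1\le2Y/X$. Then $\mathcal V\times\mathcal W$ contains every pair in the range with $m\in\cQ$, and it injects into $\cF(1,Y)$. We regard $E$ as a matrix on $\mathcal V\times\mathcal W$, and claim that
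\begin{equation}\label{trace}
\|E\|_1\ll Y\log N.
\end{equation}

Apply the inverse of $g_{a_1}\cdots g_{a_j}$, which only permutes $\cH_D$. The vectors $\binom10$ and $\binom am$ become $\pm\binom{v_1}{-v_2}$ and $\binom{w_2}{w_1}$. So for each $h$, transversality is a condition on $v$ together with a condition on $w$. Imposing it does not increase $\|\cdot\|_1$.

Next divide $[0,1]$ into intervals of length $\tau$. Each of them is separated from $[-\infty,-1]$. By Lemma \ref{prod}, the matrix $F(h(-v_1/v_2),h(w_2/w_1))$ has rank at most $1/\tau$. As $|\mathcal V||\mathcal W|\ll Y^2$, its trace norm is $O(Y)$.

Finally, extend $\Theta$ continuously by constants outside $[Y/4,8Y]$. Let $w^{(i)}$ be $w$ with its coordinates rounded down to multiples of $2^i$. For $2^i\le2X$, the matrix $\Theta(v\cdot w^{(i)})-\Theta(v\cdot w^{(i+1)})$ has rank $O(X^2/4^i)$ and entries $O(2^i/X)$, so its trace norm is $O(Y)$. Summing over $i$ gives $\|\Theta(v\cdot w)\|_1\ll Y\log N$. Averaging over $h$ now proves \eqref{trace}.

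We have $Y^{1/3}\le2KN^{-\eta}$. So Theorem \ref{bil}, with \eqref{HS} and \eqref{trace}, shows that $(KY)^{-1}\sum_{v\cdot w\in\cQ}E(v,w)$ is negligible. Sum over the dyadic ranges and use $|\cH_D|Y\ll N\log N$. The left side of \eqref{large} is then $O(KN^{1-3/M})$. Since $\varepsilon\le1/M$, this is a contradiction for large $N$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Summing Theorem \ref{main} over $r\le(2N)^\theta$ and over dyadic ranges gives the bound for the exceptions in (1). By the upper bound sieve \cite[Theorem 2.2]{HR}, the proportion of $q\in[N,2N]$ with no prime factor in $[(2N)^\eta,N^\theta]$ is $O(\eta/\theta)$. The proportion divisible by the square of such a prime is $o(1)$. This proves (1).

The same sieve shows that for all but $O(\eta x)+o(x)$ integers $n\in[x,2x]$, there is a prime $r\Vert n^2+1$ in $[x^{3\eta},x^{1/3}]$. By (1) with $\theta=1/5$, only $O(x^{14/15+2\eta})=o(x)$ of these values violate \eqref{asym}. This proves (2).
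\end{proof}

\end{document}
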